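\documentclass[reqno]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title[Calibrations, Noether Theory, and Hexagonal Patterns]
{Calibrations, Covariant Noether Theory, and Hexagonal Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

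\begin{abstract}
We prove crystallization for the Swift--Hohenberg (Landau--Brazovskii) energy
in the plane. For all parameters near the onset of pattern formation we find
every minimizer of the energy per unit area, with no lattice or symmetry
prescribed. Up to Euclidean motions, the minimizer is the uniform state, an
exactly periodic hexagonal pattern, or an exactly periodic pattern of straight
stripes, and these phases are separated by two curves of first order
transitions. In any bounded ground state, the defects occupy an area of order
at most $R$ in a square of side $R$. The same phase diagram is proved for the
Ohta--Kawasaki energy of diblock copolymers. The proof has two geometric parts.
The associative $3$-form on $\R^7$, placed on the $3$-jets of solutions of the
Helmholtz equation, gives a sharp pointwise lower bound for the limiting
energy. The Noether currents of the Euclidean group then supply null
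Lagrangians which make this bound exact at positive amplitude.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

A field theory invariant under the Euclidean group usually has many periodic
solutions, such as stripes, squares and hexagons. The problem of pattern
selection is to decide which configuration has the least energy. Once a lattice
is fixed, bifurcation theory reduces this to a finite-dimensional question.
Fixing the lattice, however, removes almost all of the competitors, among them
superlattices, approximations to quasicrystals, and patterns with defects.

Marsden and Shkoller [1999], building on Bridges [1996], use multisymplectic
geometry to describe periodic solutions of $\triangle\phi+V'(\phi)=0$ as
constrained critical points on a loop space, to which an index is attached.
They note that their Noether theory allows any subgroup of the Euclidean group,
and they name hexagonal patterns as a reason for this generality. The index
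compares a pattern with others of its own kind, and so leaves the selection
problem open. For their first order Lagrangian no pattern does better than the
constants. The standard Lagrangian for which patterns do win is
\begin{equation}
{\mathcal L}(u)=\tfrac12\big((1+\triangle)u\big)^2-\tfrac{\mu}{2}u^2
-\tfrac{\gamma}{3}u^3+\tfrac14u^4,\qquad u:\R^2\to\R .
\label{SH}
\end{equation}
It goes back to Brazovskii [1975] and Swift and Hohenberg [1977]; see Cross and
Hohenberg [1993]. After a constant shift of $u$ it is also the phase field
crystal energy of Elder and Grant [2004] at fixed chemical potential.

The expected answer comes from keeping three Fourier modes, a calculation that
goes back to work on convection such as Busse [1967]. Existence and stability
of the patterns are treated in Buzano and Golubitsky [1983] and Mielke [1997].
Much less is known about global minimality. Periodicity of minimizers for
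energies of this kind in one dimension is due to Leizarowitz and Mizel [1989]
and M\"uller [1993]. In higher dimensions there are criteria for minimality of
the uniform state (Shirokoff et al [2015], Ignat and Zorgati [2020]), and
equidistribution of energy for a sharp interface model (Alberti et al [2009]).
The triangular lattice is known to be optimal for certain particle systems
(Heitmann and Radin [1980], Theil [2006], Bourne et al [2014]), and stripes for
certain nonlocal perimeter functionals (Daneri and Runa [2024]). Blanc and
Lewin [2015] review the crystallization problem. We know of no earlier proof
that a nonconstant pattern minimizes (\ref{SH}), or the energy of Ohta and
Kawasaki [1986], in the plane.

Our aim is to solve the selection problem for both energies near
$\mu=\gamma=0$. For $\gamma\ge0$, the minimizer is hexagonal between two curves
\begin{equation}
\mu_1(\gamma)=-\frac{8}{135}\gamma^2+O(\gamma^4),\qquad
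\mu_2(\gamma)=\frac{14+6\sqrt6}{15}\gamma^2+O(\gamma^4).
\label{curves}
\end{equation}
It is uniform below the first curve and striped above the second. The statement
is exact at each small value of the parameters, and it includes the transition
curves themselves. We do not treat large parameters or three dimensions.

In Section \ref{sec2} we state the theorem and construct the patterns. Section
\ref{sec3} shows that the three-mode calculation can be carried out at each
point of an arbitrary field, by means of a multisymplectic $3$-form from Harvey
and Lawson [1982]. In Section \ref{sec4} we use Noether's theorem to remove the
linear part of an invariant Lagrangian along a pattern. Section \ref{sec5}
combines these results into an energy estimate that is uniform over all
lattices. The theorem is deduced in Section \ref{sec6}, where we also treat
diblock copolymers.

\section{Periodic Patterns}
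\label{sec2}

Write $A=1+\triangle$. A function is {\bf periodic} if it is invariant under
some lattice in $\R^2$. Its mean is $\av{\cdot}$, the $L^p$ norms
$\|\cdot\|_p$ are taken with respect to this mean, and
$\|\cdot\|=\|\cdot\|_2$. The positive constants $c$ and $C$ never depend on the
lattice. Since $u\mapsto-u$ reverses the sign of $\gamma$, we take
$\gamma\ge0$.

\begin{defn}
A {\bf minimizer} is a periodic $u\in H^2_{\rm loc}$ for which
$\av{{\mathcal L}(u)}$ is least among all periodic functions, with all
lattices. A {\bf ground state} is a function $u\in H^2_{\rm loc}(\R^2)$ such
that $\int({\mathcal L}(u+\psi)-{\mathcal L}(u))\ge0$ for all
$\psi\in C_c^\infty(\R^2)$. \qquad $\Diamond$
\end{defn}

\begin{thm}
\label{main}
There are $\ep_0>0$ and functions $\mu_1,\mu_2$ satisfying (\ref{curves}) such
that the following hold when $0\le\gamma\le\ep_0$, $|\mu|\le2\ep_0^2$ and
$(\mu,\gamma)\ne(0,0)$.
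\begin{itemize}
\item[{\bf (i)}] Minimizers exist. They are exactly the Euclidean images of $0$
if $\mu\le\mu_1(\gamma)$, of a hexagonal pattern $u^3$ if
$\mu_1(\gamma)\le\mu\le\mu_2(\gamma)$, and of a striped pattern $u^1$ if
$\mu\ge\mu_2(\gamma)$. On a transition curve both adjacent phases occur, and
nothing else.
\item[{\bf (ii)}] Every minimizer is a ground state.
\item[{\bf (iii)}] Let $u$ be a bounded ground state, let $e$ be the least mean
energy, and let $\varrho(x)$ be the distance in $L^2(B_1(x))$ from $u$ to the
set of minimizers. On every square $Q$ of side $R\ge1$,
\[
\Big|\int_Q{\mathcal L}(u)-eR^2\Big|+\int_Q\varrho^2\le C(\mu,\gamma)\,R .
\]
\end{itemize}
\end{thm}

The patterns $u^i=\ep U^i$ are constructed in Lemma \ref{exact}. We rescale by
\[
\mu=\ep^2r,\quad\gamma=\ep t,\quad u=\ep v,\qquad
(r,t)\in{\mathcal C}:=\big([-2,2]\times\{1\}\big)\cup\big(\{\pm2\}\times[0,1]\big).
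\]
Then $\av{{\mathcal L}(u)}=\ep^4E(v)$, where
\[
E(v)=\Big\langle\frac{(Av)^2}{2\ep^2}+W(v)\Big\rangle,\qquad
W(v)=-\tfrac r2v^2-\tfrac t3v^3+\tfrac14v^4 .
\]

\subsection{Three modes}
Identify wave vectors with complex numbers, and put $\varpi=e^{2\pi i/3}$.

\begin{defn}
A {\bf six-wave field} is a function
$f=\sum_{l=0}^2\re(\alpha_le^{ik_l\cdot x})$ with $\alpha\in\C^3$, where $k_l$
is the unit vector $z_l=z\varpi^l$ and $|z|=1$. We set $\varphi_0=0$,
$\varphi_1=\cos x_1$ and $\varphi_3=\sum_l\cos(k_l\cdot x)$ with $z=1$. The
indices $0,1,3$ are called {\bf phases}. \qquad $\Diamond$
\end{defn}

For a six-wave field, $\av{W(f)}$ equals
\[
G(\alpha)=-\tfrac r4\sum|\alpha_l|^2-\tfrac t2\re(\alpha_0\alpha_1\alpha_2)
+\tfrac3{16}\Big(\sum|\alpha_l|^2\Big)^2-\tfrac3{32}\sum|\alpha_l|^4 .
\]
Put $r_1=-8/135$ and $r_2=(14+6\sqrt6)/15<2$. The next lemma is classical.

\begin{lemma}
\label{landau}
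Let $(r,t)\in{\mathcal C}$. The six-wave fields minimizing $G$ are the
Euclidean images of $a_i\varphi_i$, where $i=0$ for $r\le r_1t^2$, $i=3$ for
$r_1t^2\le r\le r_2t^2$, and $i=1$ for $r\ge r_2t^2$. Here $a_1^2=4r/3$, and
$a_3$ is the larger root of $\frac{15}4a^2-ta=r$. Near the set of minimizers,
$G-\min G$ is at least $c$ times the squared distance to that set.
\end{lemma}

\begin{proof}
Let $m=\sum|\alpha_l|^2>0$ and $p=\sum_{l<l'}|\alpha_l\alpha_{l'}|^2\le m^2/3$.
Newton's inequality gives $3m|\alpha_0\alpha_1\alpha_2|^2\le p^2$, with equality
only if the three moduli agree or two of them vanish. Thus
\[
G\ge-\frac{rm}4+\frac{3m^2}{32}+p\Big(\frac3{16}-\frac t{2\sqrt{3m}}\Big).
\]
The right side is affine in $p$. It is attained by a stripe at $p=0$ and by a
hexagon at $p=m^2/3$. So a nonzero minimizer is one of these two.

The best stripe has value $-r^2/6$ when $r>0$. The best hexagon has value
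$a_3^4(\tau/4-45/32)$, where $\tau=t/a_3$, and this vanishes at $\tau=45/8$.
For $r>0$ it exceeds the value of the stripe by $a_3^4(\tau^2-6\tau+45/8)/6$,
which changes sign at $\tau=3-3\sqrt6/4$. These two values of $\tau$ give $r_1$
and $r_2$.

When $0$ is a minimizer we have $r<0$. At the stripe the second variation in
$|\alpha_0|$ is positive, and the quadratic terms in $\alpha_1,\alpha_2$ are at
least $\frac14(r-ta_1)(|\alpha_1|^2+|\alpha_2|^2)$. This is positive because
$r>4t^2/3$. At the hexagon the Hessian in the moduli has eigenvalues
$a_3^2(15/4-\tau/2)$ and $a_3^2(\tau-3/4)$, and the second derivative in the
sum of the arguments is $ta_3^3/2$. All of these are positive.
\end{proof}

\subsection{The exact patterns}
From now until the end of Section \ref{sec5}, fix $(r_*,t_*)\in{\mathcal C}$.
Let $I$ be the set of minimizing phases there, let $f_*^i=a_i\varphi_i$, and
let $e_*=\min G$. The parameter $\sigma=(\ep,r,t)$ ranges over a small
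neighborhood of $\sigma_*=(0,r_*,t_*)$, and $o(1)$ refers to
$\sigma\to\sigma_*$.

We use the momentum $b=\ep^{-2}Av$ and the Hamiltonian form of the action,
\[
{\mathcal S}(v,b)=b\,Av-\tfrac12\ep^2b^2+W(v),
\]
which has no singularity at $\ep=0$.

\begin{lemma}
\label{exact}
For $i\in I$ there are functions $f^i=a\varphi_i(\kappa_i\,\cdot)$, $h^i$ and
$b^i$, all with the symmetry of $f^i$, such that $U^i=f^i+\ep^2h^i$ satisfies
\begin{equation}
AU^i=\ep^2b^i,\qquad Ab^i+W'(U^i)=0 .
\label{ham}
\end{equation}
The mean of ${\mathcal S}$ is stationary at $(U^i,b^i)$ under dilations of the
plane. We have $\kappa_i=1+O(\ep^4)$, and $f^i=f_*^i$ at $\sigma_*$. These
functions of $\kappa_ix$, and the energy $e^i=E(U^i)$, depend smoothly on
$(\ep^2,r,t)$ up to $\ep=0$.
\end{lemma}

\begin{proof}
For $i=0$ take everything to be zero and $\kappa_0=1$. Otherwise put
$\varphi=\varphi_i$ and seek $U=(a\varphi+\ep^2h)(\kappa x)$, where
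$\kappa^2=1-\ep^4\nu$ and $h$ is orthogonal to $\varphi$ and has its symmetry.
Let $\Pi$ be the projection onto such functions, and let $m(s)=(1-s)^2$.
Stationarity of $E$ in $h$, $a$ and $\kappa$ reads
\begin{align*}
m(-\kappa^2\triangle)h+\Pi W'(a\varphi+\ep^2h)&=0,\\
\ep^{-2}m(\kappa^2)a\av{\varphi^2}+\av{\varphi W'(a\varphi+\ep^2h)}&=0,\\
\ep^{-4}m'(\kappa^2)a^2\av{\varphi^2}
-\av{h\,\triangle m'(-\kappa^2\triangle)h}&=0.
\end{align*}
This system is smooth in $(\ep^2,r,t,a,\nu,h)$, with $h$ in any Sobolev space
of high order. At $\ep=0$ it is triangular. The second equation determines $a$
nondegenerately, by Lemma \ref{landau}. The first determines $h$, because the
symmetric solutions of $A\psi=0$ are the multiples of $\varphi$. The third
determines $\nu$. The implicit function theorem therefore applies. Finally set
$b^i=\ep^{-2}AU^i=\ep^2\nu f^i+Ah^i$. Since $b^i$ is a critical point of
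$\av{{\mathcal S}(U^i,\cdot)}$, stationarity of $E$ under dilations gives that
of $\av{\mathcal S}$.
\end{proof}

\section{A Multisymplectic Form on the Jet Bundle}
\label{sec3}

Let $J^k$ be the fiber of the $k$th jet bundle of real functions on $\R^2$,
with an $O(2)$-invariant Euclidean norm. A function $P$ on $J^k$ is also
regarded as a function on all higher jet spaces. We write $P[f](x)=P(j^kf(x))$,
and we call $P$ {\bf invariant} if it is $O(2)$-invariant. The operators $\Div$
and $A$, applied to functions on jets, denote total derivatives. The
{\bf orbit} of a function consists of the jets of its Euclidean images. Let
$\M_*$ be the union of the orbits of the $f_*^i$, $i\in I$.

\subsection{Jets of six-wave fields}
For $n\ge0$ put
\[
f_n=\big(-i(\partial_1+i\partial_2)\big)^nf,\qquad f_{-n}=(-1)^n\overline{f_n}.
\]
On a plane wave with unit wave vector $z$, the map $f\mapsto f_n$ has symbol
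$z^n$. Let $F=(f_n)_{|n|\le7}$ and $\fa(j^7f)=j^5Af$. The pair $(F,\fa)$ is a
linear coordinate system on $J^7$. For a six-wave field at the origin,
\begin{equation}
f_n=\sum_lz_l^n\re\alpha_l\quad(n\text{ even}),\qquad
f_n=i\sum_lz_l^n\im\alpha_l\quad(n\text{ odd}).
\label{seq}
\end{equation}
Let $\V$ be the set of all such $F$, and put
$Q_{nm}=f_{n+6}f_m-f_nf_{m+6}$. These minors vanish on six-wave fields.

\begin{lemma}
\label{minors}
We have $\sum_{-7\le n<m\le1}|Q_{nm}|^2\ge c|F|^2\dist(F,\V)^2$. A nonzero
six-wave field depends smoothly on its $6$-jet at a point.
\end{lemma}

\begin{proof}
The vectors $F^-=(f_{-7},\dots,f_1)$ and $F^+=(f_{-1},\dots,f_7)$ have the same
length, which is at least $|F|/\sqrt2$. By Lagrange's identity the sum equals
\[
|F^-|^4-|(F^+,F^-)|^2\ge\tfrac12|F^-|^2\min_{|\zeta|=1}|F^+-\zeta F^-|^2 .
\]
For each $\zeta$, the solutions of $F^+=\zeta F^-$ form the six-dimensional
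space (\ref{seq}) with $z^6=\zeta$. The inequality follows by compactness of
the circle. For the second claim, the relation
$(f_0,\dots,f_6)=\zeta(f_{-6},\dots,f_0)$ determines $\zeta$ smoothly. The
amplitudes are then linear in the jet.
\end{proof}

Consequently, for $k\ge6$ the orbits of the $f_*^i$ are disjoint compact
submanifolds of $J^k$. The orbit of $f^i_*$ is diffeomorphic to the quotient of
the Euclidean group by the symmetry group of $f_*^i$.

\subsection{The three-form}
On $\R\times\C^3$, with coordinates $(w_0,w_1,w_2,w_3)$, put
$\omega_l=\frac i2dw_l\wedge d\bar w_l$, $\omega=\omega_1+\omega_2+\omega_3$ and
\[
\Omega=dw_0\wedge\omega+\re(dw_1\wedge dw_2\wedge dw_3).
\]
This closed nondegenerate form is the associative calibration of Harvey and
Lawson [1982]. It satisfies
\begin{equation}
|\Omega(u,u',u'')|\le|u\wedge u'\wedge u''| .
\label{comass}
\end{equation}
Indeed, every $3$-plane contains orthonormal vectors $u,u'\in\C^3$. The
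covector $\Omega(u,u',\cdot)=\omega(u,u')dw_0+\re\det(u,u',\cdot)$ then has
squared length $\omega(u,u')^2+1-|(u,u')_\C|^2=1$.

We transfer $\Omega$ to jets by the map
\[
w(F)=\Big(-\tfrac1{\sqrt3}f_0,\ \sqrt{\tfrac23}\,f_1,\ \sqrt{\tfrac23}\,f_2,\
-\tfrac i{\sqrt3}\overline{f_3}\Big).
\]
The point of this choice is that one form serves for every orientation $z$.

\begin{lemma}
\label{pull}
For each $z$, the map $\alpha\mapsto w(F)$ given by (\ref{seq}) is a real linear
isometry. It pulls $\Omega$ back to
$\re(d\alpha_0\wedge d\alpha_1\wedge d\alpha_2)$.
\end{lemma}

\begin{proof}
Parseval's identity on ${\mathbb Z}_3$ gives
$3\sum(\re\alpha_l)^2=f_0^2+2|f_2|^2$ and
$3\sum(\im\alpha_l)^2=2|f_1|^2+|f_3|^2$. So the map is an isometry. Put
$\hat\alpha_n=\sum_l\varpi^{ln}\alpha_l$. By (\ref{seq}), $z^3w_3$ is real, and
\[
\hat\alpha_0=-\sqrt3\,(w_0+iz^3w_3),\qquad
\hat\alpha_1=z^{-1}f_1+z^2\overline{f_2},\qquad
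\hat\alpha_2=z^{-2}f_2-z\overline{f_1}.
\]
Hence $d\hat\alpha_1\wedge d\hat\alpha_2
=3i(\omega_1+\omega_2)+3\re(z^{-3}dw_1\wedge dw_2)$. Since
$\det(\varpi^{ln})=-3\sqrt3\,i$, we get
\[
d\alpha_0\wedge d\alpha_1\wedge d\alpha_2
=-i\big(dw_0+i\,d(z^3w_3)\big)\wedge
\big(i(\omega_1+\omega_2)+\re(z^{-3}dw_1\wedge dw_2)\big).
\]
Take real parts, and note that $\omega_3$ vanishes when $z^3w_3$ is real.
\end{proof}

Let $p_0=1/\sqrt3$, $p_1=\sqrt{2/3}\,\re z^2$ and $p_2=-\sqrt{2/3}\,\im z^2$.
Regard these as Laurent polynomials on the unit circle, and let them act on
sequences by the rule $(z^mF)_n=f_{n+m}$. The vectors $u_l=w(p_lF)$ involve
only the $f_n$ with $|n|\le5$.

\begin{defn}
The {\bf intensity matrix} $S$ of a jet is the Gram matrix of $u_0,u_1,u_2$.
Its {\bf triad product} is $T=\Omega(u_0,u_1,u_2)$. With
$(r,t)=(r_*,t_*)$, we put
\[
\ell=-\tfrac r4\tr S-\tfrac t2T+\tfrac3{16}(\tr S)^2-\tfrac3{32}\tr S^2 .
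\qquad\Diamond
\]
\end{defn}

The matrix $(p_l(z_m))$ is a rotation for every $z$. By Lemma \ref{pull}, a
six-wave field therefore has $T=\re(\alpha_0\alpha_1\alpha_2)$ at every point,
and the eigenvalues of $S$ are the $|\alpha_l|^2$. Thus $\ell=G(\alpha)$ on
$\V$. For an arbitrary jet, (\ref{comass}) gives $|T|\le\sqrt{\det S}$. If
$s_0^2,s_1^2,s_2^2$ are the eigenvalues of $S$, with $s_l\ge0$, it follows that
\begin{equation}
\ell\ge G(s_0,s_1,s_2)\ge e_*\qquad\text{on every jet.}
\label{point}
\end{equation}

\subsection{The limiting energy}
We now compare the means of $\ell$ and $W$. The {\bf symbol} of a homogeneous
polynomial of degree $n$ in the derivatives of $f$ is the symmetric polynomial
$s(k_1,\dots,k_n)$ obtained by inserting plane waves. The mean of the
polynomial is $\sum s\prod\hat f(k_l)$, summed over $\sum k_l=0$. A tuple of
unit vectors with sum zero is called {\bf resonant}. The resonant triples are
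equilateral. The resonant quadruples are the permutations of $(k,-k,k',-k')$,
a fact that underlies the $L^4$ estimate of Zygmund [1974].

\begin{lemma}
\label{divide}
Let $P$ be a real homogeneous polynomial of degree $n\in\{2,3,4\}$ on a jet
space, whose symbol vanishes on resonant tuples. Then there is a polynomial $R$
of degree $n-1$ such that $\av{P[f]}=\av{R[f]\,Af}$ for all smooth periodic
$f$.
\end{lemma}

\begin{proof}
It suffices to show that the symbol lies in the ideal generated by $\sum k_l$
and the $1-|k_l|^2$. Modulo the latter, it is a Laurent polynomial in the
complex coordinates $z_l$ of the $k_l$. The remaining generators are $\sum z_l$
and $\sum z_l^{-1}$. Eliminate $z_n$ using the first. For $n=2$ the second is
then zero, and the claim is clear. For $n=3$ and $n=4$ the second becomes a
unit times
\[
z_1^2+z_1z_2+z_2^2,\qquad (z_1+z_2)(z_1+z_3)(z_2+z_3),
\]
respectively. These are products of distinct linear forms. Resonant tuples are
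Zariski dense in the zero set of each factor, so each factor divides the
symbol.
\end{proof}

\begin{prop}
\label{limit}
There are invariant polynomials $\Lambda$ and $R$ on some $J^k$, of degrees at
most $4$ and $3$, such that at $(r_*,t_*)$
\begin{equation}
\av{W(f)}=\av{\Lambda[f]+R[f]\,Af}\qquad\text{for all smooth periodic }f.
\label{nullid}
\end{equation}
Moreover $\Lambda\ge e_*$, with equality on $\M_*$, and
\begin{equation}
\Lambda(\bj)-e_*+C(1+|\bj|_7^2)|\fa\bj|^2\ge c(\delta^2+d^4).
\label{coerc}
\end{equation}
Here $|\cdot|_7$ is the norm of $J^7$, and $d$ is the distance from $\bj$ to
$\M_*$ in $J^7$. We put $\delta=|f_0|$ if $0$ is a nearest point of $\M_*$, and
$\delta=d$ otherwise.
\end{prop}

\begin{proof}
On six-wave fields, $f^2$ and $\frac12\tr S$ have equal means, and so do $f^3$
and $\frac32T$. Hence their symbols agree on resonant pairs and triples.

For the quartic terms, let $k,k'$ be unit vectors at an angle $\theta$, and put
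\[
\beta=\sum_lp_l(k)p_l(k')=\tfrac13(1+2\cos2\theta).
\]
The symbol of $|w(F)|^2$ at $(k,-k')$ is
\[
\tfrac13(1+2\cos\theta+2\cos2\theta+\cos3\theta)=(1+\cos\theta)\beta .
\]
Averaging over the pairings of $(k,-k,k',-k')$, we find that $(\tr S)^2$ and
$\tr S^2$ have the symbols
\[
\tfrac13\big[4+2\beta^4(1+\cos^2\theta)\big],\qquad
\tfrac13\big[4\beta^2+\beta^2(1+\beta^2)(1+\cos^2\theta)\big].
\]
The symbol of $f^4-\frac34(\tr S)^2+\frac38\tr S^2$ is therefore
\begin{equation}
\frac{\beta^2}8\big[4+(1+\cos^2\theta)(1-3\beta^2)\big]
=\frac{\sin^23\theta}{108}\big[5+10(1+\cos2\theta)+(1+\cos4\theta)\big].
\label{slack}
\end{equation}

The minor $Q_{nm}$ has symbol
$\frac12(z_1^6-z_2^6)(z_1^nz_2^m-z_1^mz_2^n)$ on unit vectors. On the same
quadruple this gives the symbols
\[
\begin{array}{lll}
|Q_{nm}|^2:&\frac43\sin^23\theta&(n-m\text{ odd}),\\[2pt]
|Q_{nm}|^2:&\frac43\sin^23\theta\,(1-\cos(n-m)\theta)&(n-m\text{ even}),\\[2pt]
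|Q_{l+1,0}-Q_{l,1}|^2:&\frac83\sin^23\theta\,(1+\cos l\theta)&(l\text{ even}).
\end{array}
\]
Use $2=(1-\cos l\theta)+(1+\cos l\theta)$ on a small part of the constant $5$
in (\ref{slack}). We see that (\ref{slack}) is the symbol of a positive
combination $\Sigma$ of these squares, in which every $|Q_{nm}|^2$ with
$-7\le n<m\le1$ occurs. Set $\Lambda=\ell+\frac14\Sigma$. Lemma \ref{divide}
gives (\ref{nullid}). By (\ref{point}), $\Lambda\ge e_*$, with equality on
$\M_*$.

By Lemma \ref{minors}, $\Lambda-e_*$ is at least
\[
\Lambda_1(F)=\ell-e_*+c|F|^2\dist(F,\V)^2 .
\]
Let $d_F$ be the distance from $F$ to the sequences of the points of $\M_*$.
Lemma \ref{landau} shows that $\Lambda_1=0$ only when $d_F=0$. The quartic part
of $\Lambda_1$ is at least $\frac3{32}(\tr S)^2+c|F|^2\dist(F,\V)^2$. This is
positive for $F\ne0$, and so $\Lambda_1\ge cd_F^4$ for large $F$.

If $0\in I$, then $r_*<0$ and $e_*=0$. Near $F=0$ we then have
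$\ell\ge c\tr S$, whence $\Lambda_1\ge c(f_0^2+|F|^4)$.

Near a nonzero point of $\M_*$, the function $\sqrt{\ell-e_*}$ is Lipschitz,
being the square root of a nonnegative smooth function. On $\V$ it is at least
$cd_F$, by Lemma \ref{landau}. Comparing $F$ with its nearest point in $\V$
gives $\Lambda_1\ge cd_F^2$.

Compactness covers the remaining $F$. Now (\ref{coerc}) follows from
$d\le C(d_F+|\fa\bj|)$, together with the bound $\delta^2\le Cd^4$ away from
$\M_*$. Finally, average $\Lambda$ and $R$ over $O(2)$. This preserves all the
stated properties.
\end{proof}

\section{Covariant Noether Theory}
\label{sec4}

At positive $\ep$ the Lagrangian changes by a small amount. This change is of
first order in the distance to a pattern, and so it cannot be absorbed by
(\ref{coerc}) as it stands. We show that its linear part is a divergence. The
obstruction is the mean of the stress tensor, obtained from the Noether
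currents as in Gotay and Marsden [1992].

\begin{defn}
A smooth invariant function $P$ on $J^k$ is {\bf stationary} at a periodic
function $\varphi$ if $\varphi$ solves the Euler--Lagrange equation of $P$, and
the derivative of $\av{P[\varphi(\lambda\,\cdot)]}$ vanishes at $\lambda=1$.
\qquad $\Diamond$
\end{defn}

\begin{prop}
\label{noether}
Let $k\ge8$, let $\varphi$ be one of the $f_*^i$, and fix a neighborhood of its
orbit in $J^k$. For each $P$ stationary at $\varphi$ there is
$X\in C^\infty(J^k;\R^2)$, supported in a fixed compact subset of this
neighborhood, such that
\[
P-\av{P[\varphi]}-\Div X
\]
and its differential vanish on the orbit of $\varphi$ in $J^{k+1}$. The map
$P\mapsto X$ is linear and continuous in the $C^\infty$ topologies.
\end{prop}

\begin{proof}
We may assume $\av{P[\varphi]}=0$. Let $P'$ be the linearization of
$f\mapsto P[f]$ at $\varphi$. Integration by parts and the Euler--Lagrange
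equation give
\[
P'\psi=\dv\Theta\psi ,
\]
where $\Theta$ is a linear differential operator of order $k-1$. It is the
Cartan form evaluated along $\varphi$. If $\varphi=0$, then $\Theta$ has
constant coefficients, and we take for $X$ the map $\Theta$ times a cutoff.

Suppose $\varphi\ne0$, and let $\Gamma$ be its symmetry group. In this proof,
periodic means invariant under all translations in $\Gamma$. The coefficients
of $\Theta$ are periodic. By averaging over the finite point group, we make
$\Theta$ equivariant under $\Gamma$. The periodic vector field
$X_0=\nabla\triangle^{-1}P[\varphi]$ is also equivariant.

For a Killing field $\xi$ define the Noether current
\[
N_\xi=\Theta(\xi\cdot\nabla\varphi)-[\xi,X_0].
\]
Invariance of $P$ gives $P'(\xi\cdot\nabla\varphi)=\xi\cdot\nabla P[\varphi]$.
This is also the divergence of $[\xi,X_0]$. Hence $\dv N_\xi=0$.

The currents $N_1,N_2$ of the two unit translations are periodic. Their means
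form the matrix $\av{\Theta^l(\partial_m\varphi)}$, which commutes with the
point group. For the hexagon it is therefore scalar. For the stripe it is
diagonal, and $N_2=0$. By the Leibniz rule, $\Theta(x\cdot\nabla\varphi)$
differs from $\sum x_m\Theta(\partial_m\varphi)$ by a periodic field. So the
trace of the matrix is
\[
\av{P'(x\cdot\nabla\varphi)-x\cdot\nabla P[\varphi]}
=\frac d{d\lambda}\Big|_{\lambda=1}\av{P[\varphi(\lambda\,\cdot)]}=0 .
\]
In both cases the matrix vanishes. Thus $N_m=\nabla^\perp y_m$, with $y_m$
periodic of mean zero.

Write $\xi=\xi^0+\vartheta x^\perp$, with $\xi^0$ and $\vartheta$ constant. The
Leibniz rule gives
\[
N_\xi-\nabla^\perp(y_1\xi_1+y_2\xi_2)=\vartheta N_3 ,
\]
where $N_3$ is periodic and divergence free. The half-turn $x\mapsto-x$ belongs
to $\Gamma$. Hence $N_1,N_2$ are even, $y_1,y_2$ are odd, and $N_3$ is odd. So
$N_3$ has mean zero, and $N_3=\nabla^\perp y_3$ with $y_3$ periodic of mean
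zero. We have shown that
\[
N_\xi=\nabla^\perp y_\xi,\qquad y_\xi=y_1\xi_1+y_2\xi_2+\vartheta y_3 .
\]

By Lemma \ref{minors}, the map $\xi\mapsto j^6(\xi\cdot\nabla\varphi)(x)$ is
injective for the hexagon. For the stripe its kernel consists of the
translations along the stripe, on which $y_\xi=0$. In the coordinates
$(\xi(x),\vartheta)$, both this map and $\xi\mapsto y_\xi(x)$ are periodic in
$x$. There is therefore an operator ${\mathcal Y}$ of order $6$, with smooth
periodic coefficients, such that
${\mathcal Y}(\xi\cdot\nabla\varphi)=y_\xi$ for all $\xi$. We make it unique by
letting it vanish on the jets orthogonal to the range of the map. Replace
$\Theta$ by $\Theta-\nabla^\perp{\mathcal Y}$, and average again over the point
group. The new operator is equivariant and satisfies
\begin{equation}
\dv\Theta\psi=P'\psi,\qquad\Theta(\xi\cdot\nabla\varphi)=[\xi,X_0].
\label{compat}
\end{equation}

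We now prescribe $X$ to first order along the orbit. For a Euclidean motion
$g$, let $X[\varphi\circ g]=g^*X_0$, and let the linearization of $X$ at
$\varphi\circ g$ send $\psi\circ g$ to $g^*\Theta\psi$. These data are well
defined by $\Gamma$-equivariance. The second identity in (\ref{compat}) says
that the prescribed differential agrees, on vectors tangent to the orbit, with
the derivative of the prescribed values. Extend $X$ affinely along the normal
fibers of a tubular neighborhood, and multiply by a fixed cutoff. Along each
$\varphi\circ g$, the function $\Div X$ has the same value as $P$, since
$\dv X_0=P[\varphi]$. It has the same linearization by (\ref{compat}). Every
step is linear and continuous in $P$.
\end{proof}

\section{The Energy Estimate}
\label{sec5}

\begin{thm}
\label{estimate}
Given $M$, there is $c>0$ such that the following holds for all $\sigma$ near
$\sigma_*$ with $\ep>0$. Let $v\in H^2_{\rm loc}$ be periodic, with
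$|v|\le M\ep^{-1/2}$. Then one can assign to each point $x$, measurably, a
phase $i(x)\in I$ and a Euclidean image $U_x$ of $U^{i(x)}$ so that
\[
E(v)\ge\av{e^{i(x)}}+c\,\big\langle\|v-U_x\|^2_{L^2(B_1(x))}\big\rangle .
\]
\end{thm}

We prepare for the proof with a change of variables and two lemmas.

Let $\M$ be the union of the orbits of the $f^i$, $i\in I$. A dilation by
$1+O(\ep^4)$, followed by multiplication by $1+o(1)$, sends $f^i$ to $f_*^i$.
Let $D_i$ be the induced linear map of jets, with $D_0$ the identity. Choose
invariant cutoffs $\rho_i$ on $J^6$, with disjoint compact supports and equal
to $1$ near the orbits of the $f_*^i$. Put
\[
\Psi(\bj)=\bj+\sum_{i\in I}\rho_i(\bj)(D_i-1)\bj .
\]
This equivariant map sends $\M$ onto $\M_*$. It tends to the identity in
$C^\infty_{\rm loc}$, and $|\Psi\bj-\bj|\le o(1)|\bj|$.

A function on the plane with the symmetry of $f^i$ defines an invariant
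function on the orbit of $f^i$ in $J^6$. We extend it using $D_i$, the nearest
point retraction onto the orbit of $f_*^i$, and a cutoff. In this way we obtain
invariant functions $H$ and $B$ on $J^6$ with
\[
H[f^i]=h^i,\qquad B[f^i]=b^i\qquad(i\in I).
\]
They are supported in a fixed compact set, and depend continuously on $\sigma$
in $C^\infty$. Define
\[
V=f+\ep^2H,\qquad Z=B-AH,\qquad\Phi_\sigma={\mathcal S}(V,B).
\]
Then $V[f^i]=U^i$ and $\ep^2Z[f^i]=Af^i$. The functions $AH$, $AB$ and $Z$ grow
at most quadratically on $J^8$. By Lemma \ref{exact}, $\Phi_\sigma$ is
stationary at each $f^i$, with mean $e^i$.

\begin{lemma}
\label{Ylemma}
Let $B_*$ be the value of $B$ at $\sigma_*$. Then $Y=R+B_*$ vanishes on $\M_*$.
\end{lemma}

\begin{proof}
We have $\Phi_{\sigma_*}=B_*Af+W(f)$. By (\ref{nullid}), it has the same mean as
\begin{equation}
L=\Lambda+Y\,Af
\label{Ldef}
\end{equation}
on every smooth periodic function. So $L$ is stationary at $f_*^i$. The same is
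true of $\Lambda$, which attains its minimum on $\M_*$, and hence of $Y\,Af$.
Since $Af_*^i=0$, the Euler--Lagrange equation of $Y\,Af$ reads
$A(Y[f_*^i])=0$. The function $Y[f_*^i]$ has the symmetry of $f_*^i$, so it
equals $s f_*^i$ for a constant $s$. The derivative under dilation is then
$-2s\av{(f_*^i)^2}$, which forces $Y[f_*^i]=0$.
\end{proof}

For a smooth periodic $f$, let $d(x)$ be the distance from $j^7f(x)$ to $\M$.
Choose a nearest point as a measurable function of the jet. It is the jet at
$x$ of a Euclidean image $f_x$ of some $f^{i(x)}$. Put
$d_k(x)=|j^k(f-f_x)(x)|$. Let $\delta(x)=|f(x)|$ if $i(x)=0$, and
$\delta(x)=d(x)$ otherwise.

\begin{lemma}
\label{chain}
Suppose that $f$ has Fourier support in the disc of radius $3$. For $p=2,4$,
every $k$, and every $y\in\R^2$,
\begin{equation}
\|j^k(f-f_x)(x+y)\|_p\le C_k(1+|y|)^2\|d\|_p ,
\label{prop}
\end{equation}
where the norm is taken in $x$. Moreover $\|d\|\le C(\|\delta\|+\|d\|_4^2)$.
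\end{lemma}

\begin{proof}
By Lemma \ref{minors}, there is a uniformly Lipschitz map ${\mathcal F}$ such
that $\nabla j^6g={\mathcal F}(j^6g)$ for every Euclidean image $g$ of an $f^i$.
The same lemma shows that two such images satisfy
\begin{equation}
|g-g'|(x+y)\le C(1+|y|)\,|j^6(g-g')(x)| .
\label{two}
\end{equation}
Comparison with $f_x$ at $x$ gives $|\nabla j^6f-{\mathcal F}(j^6f)|\le Cd$.
For $|y|\le1$, Gronwall's inequality on the segment from $x$ to $x+y$ yields
\[
|j^6(f-f_x)(x+y)|\le C\Big(d(x)+\int_0^1d(x+sy)\,ds\Big).
\]
Hence $\|j^6(f_{x+y}-f_x)(x+y)\|_p\le C\|d\|_p$. For general $y$, divide the
segment into $\lceil|y|\rceil$ equal steps, and apply (\ref{two}) to each
consecutive pair. This proves (\ref{prop}) for $k=0$. The derivatives of
$f-f_x$ are its convolutions with fixed Schwartz kernels. So Minkowski's
inequality gives (\ref{prop}) for all $k$.

At points where $i\ne0$ we have $|j^7f|\ge c$. Thus
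$|f|\le\delta+C|j^7f|^2$ everywhere. If $i(x)=0$, then $f_x=0$, and for a fixed
rapidly decreasing $K\ge0$,
\[
d(x)\le\int K(y)\big(\delta(x+y)+C|j^7(f-f_x)(x+y)|^2\big)\,dy .
\]
Take the $L^2$ norm and use (\ref{prop}) with $p=4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{estimate}]
Let $\chi$ be a smooth radial Fourier multiplier with values in $[0,1]$, equal
to $1$ on the disc of radius $2$ and supported in the disc of radius $3$. For
small $\ep$, the map $g\mapsto v-\ep^2H[\chi g]$ is a contraction on bounded
functions with the periods of $v$. Let $g$ be its fixed point, and put
\[
f=\chi g,\qquad\psi=g-f,\qquad q=Av-\ep^2B[f].
\]
Then $v=V[f]+\psi$ and $Ag=q+\ep^2Z[f]$. Also
\begin{equation}
\|j^kf\|_\infty\le C_k\,\ep^{-1/2}.
\label{sup}
\end{equation}
All errors will be measured against
\[
\D=\ep^{-2}\|q\|^2+\av{d^2+d^4}.
\]
By (\ref{prop}) and (\ref{sup}), $\av{d_k^2+d_k^4}\le C_k\D$ and
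$\|d_k+d_k^3\|\le C_k\ep^{-1/2}\D^{1/2}$.

\smallskip\noindent{\it Step 1. The fast variables.} We claim that
\begin{equation}
\|\psi\|+\|\fa\Psi(j^7f)\|\le C\ep\,\D^{1/2}.
\label{fast}
\end{equation}
The function $\ep^2Z[f_x]=Af_x$ is fixed by $\chi$. So, for each $x$,
\begin{align*}
A\psi&=(1-\chi)q+\ep^2(1-\chi)(Z[f]-Z[f_x]),\\
A(f-f_x)&=\chi q+\ep^2\chi(Z[f]-Z[f_x]).
\end{align*}
The quadratic growth of $Z$ and (\ref{prop}) give
$\|(Z[f]-Z[f_x])(x+y)\|\le C(1+|y|)^4\D^{1/2}$. Evaluate the first identity,
and the $5$-jet of the second, at $x$. It follows that $\|A\psi\|$ and
$\|j^5A(f-f_x)(x)\|$ are at most $C\ep\D^{1/2}$. The Fourier support of $\psi$
gives $\|\psi\|\le\|A\psi\|$.

Next, $|\fa D_i\bj|\le C(|\fa\bj|+\ep^4|\bj|)$ on $J^7$. For $\bj'\in\M$ we
have $\fa\Psi\bj'=0$ and $\fa\bj'=O(\ep^4)$. Subtracting $\fa\Psi\bj'$ from
$\fa\Psi\bj$ in the definition of $\Psi$, we obtain
\[
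|\fa\Psi\bj|\le C\big(|\fa(\bj-\bj')|+\ep^4|\bj-\bj'|\big).
\]
With $\bj=j^7f(x)$ and $\bj'=j^7f_x(x)$, this completes the proof of
(\ref{fast}).

\smallskip\noindent{\it Step 2. Reduction to $\Phi_\sigma$.} Completing the
square gives
\begin{equation}
E(v)=\frac{\|q\|^2}{2\ep^2}+\av{{\mathcal S}(v,B[f])}.
\label{square}
\end{equation}
Since $W''\ge-C$,
\[
\av{{\mathcal S}(v,B[f])}\ge\av{\Phi_\sigma[f]}
+\av{\psi\,(AB+W'(V))[f]}-C\|\psi\|^2 .
\]
The function $AB+W'(V)$ vanishes on $\M$ by (\ref{ham}), and it has cubic
growth. It is thus bounded by $C(d_8+d_8^3)$. By (\ref{fast}),
\begin{equation}
E(v)\ge\frac{\|q\|^2}{2\ep^2}+\av{\Phi_\sigma[f]}-C\ep^{1/2}\D .
\label{step2}
\end{equation}

\smallskip\noindent{\it Step 3. The calibration.} With $L$ as in (\ref{Ldef}),
put
\[
P_\sigma=\Phi_\sigma-\Phi_{\sigma_*}+L-L\circ\Psi .
\]
These are functions on a fixed $J^k$ with $k\ge8$. On every smooth periodic
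function,
\begin{equation}
\av{\Phi_\sigma}=\av{L\circ\Psi}+\av{P_\sigma}.
\label{split}
\end{equation}
Near each component of $\M$, the map $\Psi$ equals $D_i$. Away from $\M$, the
distance from $\Psi\bj$ to $\M_*$ is comparable to $d$, and $\delta^2\le Cd^4$.
So (\ref{coerc}) holds at $\Psi(j^kf)$ with the present $\delta$ and $d$. By
Lemma \ref{Ylemma}, $|Y\circ\Psi|\le C(d_k+d_k^3)$. Using (\ref{sup}),
(\ref{fast}) and the last assertion of Lemma \ref{chain}, we conclude that
\begin{equation}
\av{L\circ\Psi[f]}\ge e_*+c\av{\delta^2+d^4}-C\ep^{1/2}\D
\ge e_*+c'\av{d^2+d^4}-C\ep^{1/2}\D .
\label{step3}
\end{equation}

\smallskip\noindent{\it Step 4. The Noether correction.} The function $P_\sigma$
is invariant and tends to zero in $C^\infty_{\rm loc}$. It also satisfies
$|P_\sigma(\bj)|\le o(1)(1+|\bj|^4)$, by the growth of its terms.

Both $Y$ and $Af$ vanish on $\M_*$, where $\Lambda$ attains its minimum. Hence
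$L\circ\Psi-e_*$ and its differential vanish on $\M$. By (\ref{split}),
$P_\sigma$ is stationary at each $f^i$, with mean $e^i-e_*=o(1)$.

Apply Proposition \ref{noether} to $P_\sigma\circ D_i^{-1}$, with disjoint
neighborhoods for the different phases, and undo the scalings $D_i$. We obtain
$X_\sigma$, supported in a fixed compact set and tending to zero in
$C^\infty$. The function $\tilde P=P_\sigma-\Div X_\sigma$ equals $e^i-e_*$ on
the orbit of $f^i$, and its differential vanishes there. It tends to zero in
$C^2_{\rm loc}$, and obeys the same growth bound as $P_\sigma$. Use Taylor's
formula where $d_{k+1}\le1$, and the growth bound elsewhere. This gives
\[
\tilde P[f](x)\ge e^{i(x)}-e_*-o(1)\big(d_{k+1}^2+d_{k+1}^4\big).
\]
A divergence has mean zero, and so
\begin{equation}
\av{P_\sigma[f]}\ge\av{e^{i(x)}}-e_*-o(1)\D .
\label{step4}
\end{equation}

Combining (\ref{step2})--(\ref{step4}), we find
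$E(v)\ge\av{e^{i(x)}}+c\D$ for $\sigma$ close to $\sigma_*$. Finally, put
$U_x=V[f_x]$. Then
\[
v-U_x=(f-f_x)+\ep^2(H[f]-H[f_x])+\psi .
\]
By (\ref{prop}) and (\ref{fast}), the mean of $\|v-U_x\|^2_{L^2(B_1(x))}$ is at
most $C\D$.
\end{proof}

\section{The Selection of Patterns}
\label{sec6}

\subsection{The Swift--Hohenberg energy}
It remains to verify the amplitude bound assumed in Theorem \ref{estimate}. We
use a weighted energy estimate in the manner of Mielke and Schneider [1995].
Put ${\mathcal W}(u)=-\frac\mu2u^2-\frac\gamma3u^3+\frac14u^4$, and
\[
\rho=e^{-\eta},\qquad\eta=(1+\ep^2|x-x_0|^2)^{1/2}.
\]
Then $|\nabla\eta|\le\ep$, $|\triangle\eta|\le2\ep^2$, and
$\int\rho\le C\ep^{-2}$.

\begin{lemma}
\label{apriori}
For small $\ep$, every bounded solution of $A^2u+{\mathcal W}'(u)=0$ on $\R^2$
satisfies $|u|\le M\ep^{1/2}$, where $M$ is an absolute constant.
\end{lemma}

\begin{proof}
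All derivatives of $u$ are bounded, by elliptic regularity. With $y=\rho u$,
\[
Au\cdot A(\rho^2u)=(Ay+|\nabla\eta|^2y)^2
-(2\nabla\eta\cdot\nabla y+y\triangle\eta)^2 .
\]
Also $\int|\nabla y|^2\le\int(2y^2+(Ay)^2)$. Testing the equation with
$\rho^2u$ therefore gives
\[
\int\big(\tfrac14(Ay)^2+\rho^2u^4\big)\le C\int\rho^2(\ep^2u^2+\ep|u|^3)
\le\tfrac12\int\rho^2u^4+C\ep^2 .
\]
Both $y$ and $Ay$ are thus $O(\ep^{1/2})$ in $L^2(B_1(x_0))$. The interior
elliptic estimate bounds $u(x_0)$, and $x_0$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For each fixed lattice, the direct method gives a smooth function of least
energy. By Lemma \ref{apriori}, Theorem \ref{estimate} applies to it. So for
$\sigma$ near $\sigma_*$, every periodic $v$ has $E(v)\ge\min_{i\in I}e^i$. If
equality holds, then $v$ has least energy for its own lattice, and Theorem
\ref{estimate} applies to $v$. Hence, for almost every $x$, $v$ agrees on
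$B_1(x)$ with an image of some $U^i$ of least energy. The $U^i$ are real
analytic, so $v$ is a single such image.

Finitely many of these neighborhoods cover $\{0\}\times{\mathcal C}$, and this
determines $\ep_0$. The set $I$ has two elements only at $(r_1,1)$ and
$(r_2,1)$, near which $\ep=\gamma$. At $\ep=0$,
\[
\partial_re^0=0,\qquad\partial_re^3=-\tfrac34a_3^2,\qquad
\partial_re^1=-\tfrac13r .
\]
At $r=r_2$ we have $a_3=2(4+\sqrt6)/15$, so that $\frac34a_3^2<\frac13r_2$. The
energies therefore cross transversally at both points, along curves
$r=r_l+O(\gamma^2)$. This proves {\bf (i)}.

For {\bf (ii)}, repeat a given $\psi\in C_c^\infty$ periodically along a
sufficiently sparse lattice of periods of the minimizer, and apply {\bf (i)}.

For {\bf (iii)}, note that $u$ solves the Euler--Lagrange equation. So
$|u|\le M\ep^{1/2}$, and its derivatives are uniformly bounded. Replace $u$ by
a minimizer inside $Q$, interpolating within unit distance of $\partial Q$.
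Since $u$ is a ground state, $\int_Q{\mathcal L}(u)\le eR^2+CR$. Now cut $u$
off within unit distance of $\partial Q$ instead, and extend it periodically.
This changes the energy in $Q$ by $O(R)$, and Theorem \ref{estimate} applies to
the result. It gives $\int_Q{\mathcal L}(u)\ge eR^2-CR$. It also shows that the
set where $e^{i(x)}$ is not minimal has area $O(R)$, and that the integral of
$\varrho^2$ over the rest of $Q$ is $O(R)$. As $\varrho$ is bounded, the proof
is complete.
\end{proof}

\subsection{Diblock copolymers}
The energy of Ohta and Kawasaki [1986], for a composition $\bar m+u$ with
$\av u=0$, is
\[
\Big\langle\tfrac12|\nabla u|^2+\tfrac12|\nabla\triangle^{-1}u|^2
+\tfrac14\big((\bar m+u)^2-\lambda\big)^2\Big\rangle .
\]
Up to a constant, it equals
\begin{equation}
\big\langle\tfrac12|\nabla\triangle^{-1}Au|^2+{\mathcal W}(u)\big\rangle,
\qquad\mu=\lambda-2-3\bar m^2,\quad\gamma=-3\bar m .
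\label{OK}
\end{equation}
Its phase diagram is studied by formal and numerical methods in Choksi et al
[2009].

\begin{thm}
\label{copoly}
Assertion {\bf (i)} of Theorem \ref{main} holds for (\ref{OK}), among all
periodic $H^1_{\rm loc}$ functions of mean zero. The transition curves again
satisfy (\ref{curves}).
\end{thm}

\begin{proof}
Sections \ref{sec3} and \ref{sec4} do not involve the quadratic part of the
energy. Three changes are needed elsewhere.

First, in Lemma \ref{exact} take $m(s)=(1-s)^2/s$, and require $h$ to have mean
zero. The implicit function argument is unchanged. Put
\[
{\mathcal S}(v,b)=b\,Av-\tfrac12\ep^2|\nabla b|^2+W(v).
\]
Define $b^i$ by $-\ep^2\triangle b^i=AU^i$, choosing its mean so that
$Ab^i+W'(U^i)=0$. Then $\av{\mathcal S}$ is stationary at $(U^i,b^i)$ under all
periodic variations of both fields, and under dilations.

Second, in Section \ref{sec5} take
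\[
Z=-\triangle B-AH,\qquad q=\nabla(-\triangle)^{-1}Av-\ep^2\nabla B[f].
\]
The identity (\ref{square}), the relation $\ep^2Z[f^i]=Af^i$, the growth bounds
and the form of $\Phi_{\sigma_*}$ all persist. Now
$Ag=-\dv q+\ep^2Z[f]$. The operator $A^{-1}(1-\chi)\dv$, and all derivatives of
$\chi\dv$, are bounded on $L^2$. So (\ref{fast}) still holds, and Theorem
\ref{estimate} follows as before.

Third, we need the bound of Lemma \ref{apriori} for periodic critical points.
These are smooth, and satisfy
\[
Au=-\triangle p,\qquad Ap+{\mathcal W}'(u)=0
\]
for some periodic $p$. With $y=2u+p$,
\[
\triangle y=y-4u+{\mathcal W}'(u),\qquad\triangle u=y-3u+{\mathcal W}'(u).
\]
Let $\min u=-n$. At a minimum of $u$, the second equation gives
$\max y\ge-3n-{\mathcal W}'(-n)$. If $n$ exceeds an absolute constant, then
$4s-{\mathcal W}'(s)$ is largest on $[-n,\infty)$ at $s=-n$. At a maximum of
$y$, the first equation then gives $\max y\le-4n-{\mathcal W}'(-n)$, which is a
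contradiction. The maximum of $u$ is treated in the same way. Thus $|u|\le C$
and $|{\mathcal W}'(u)|\le C|u|$.

Test $Au=-\triangle p$ with $\rho p$, test the other equation with $\rho u$,
and subtract. This gives
\[
\int\rho\big(|\nabla p|^2+u{\mathcal W}'(u)\big)
=\int\big(2u\nabla\rho\cdot\nabla p+up\triangle\rho
+\tfrac12p^2\triangle\rho\big).
\]
Testing $Ap+{\mathcal W}'(u)=0$ with $\rho p$ gives
$\int\rho p^2\le C\int\rho(|\nabla p|^2+u^2)$. As in Lemma \ref{apriori}, it
follows that $\int\rho(|\nabla p|^2+u^4)\le C\ep^2$. So $u$ and $\nabla p$ are
$O(\ep^{1/2})$ in $L^2(B_2(x_0))$. The same holds for $p$, by Poincar\'e's
inequality and the equation $p=-\triangle p-{\mathcal W}'(u)$ tested against a
bump function. Interior estimates for this equation and for
$\triangle(u+p)=-u$ give $|u(x_0)|\le M\ep^{1/2}$.

The proof of Theorem \ref{main}{\bf (i)} now applies without change.
\end{proof}

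\begin{thebibliography}{99}
\bibitem{ACO} {\sc Alberti, G., R. Choksi, and F. Otto}, [2009], {\em Uniform
energy distribution for an isoperimetric problem with long-range interactions},
J. Amer. Math. Soc., {\bf 22}, 569--605.
\bibitem{BL} {\sc Blanc, X. and M. Lewin}, [2015], {\em The crystallization
conjecture: a review}, EMS Surv. Math. Sci., {\bf 2}, 255--306.
\bibitem{BPT} {\sc Bourne, D.P., M.A. Peletier, and F. Theil}, [2014], {\em
Optimality of the triangular lattice for a particle system with Wasserstein
interaction}, Comm. Math. Phys., {\bf 329}, 117--140.
\bibitem{Bra} {\sc Brazovskii, S.A.}, [1975], {\em Phase transition of an
isotropic system to a nonuniform state}, Sov. Phys. JETP, {\bf 41}, 85--89.
\bibitem{Bri} {\sc Bridges, T.J.}, [1996], {\em Symplecticity, reversibility and
elliptic operators}, Progr. Nonlinear Diff. Eq., {\bf 19}, 1--20.
\bibitem{Bus} {\sc Busse, F.H.}, [1967], {\em The stability of finite amplitude
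cellular convection and its relation to an extremum principle}, J. Fluid Mech.,
{\bf 30}, 625--649.
\bibitem{BG} {\sc Buzano, E. and M. Golubitsky}, [1983], {\em Bifurcation on the
hexagonal lattice and the planar B\'enard problem}, Phil. Trans. R. Soc. Lond.
A, {\bf 308}, 617--667.
\bibitem{CPW} {\sc Choksi, R., M.A. Peletier, and J.F. Williams}, [2009], {\em
On the phase diagram for microphase separation of diblock copolymers: an
approach via a nonlocal Cahn--Hilliard functional}, SIAM J. Appl. Math.,
{\bf 69}, 1712--1738.
\bibitem{CH} {\sc Cross, M.C. and P.C. Hohenberg}, [1993], {\em Pattern
formation outside of equilibrium}, Rev. Mod. Phys., {\bf 65}, 851--1112.
\bibitem{DR} {\sc Daneri, S. and E. Runa}, [2024], {\em A rigorous approach to
pattern formation for isotropic isoperimetric problems with competing nonlocal
interactions}, preprint.
\bibitem{EG} {\sc Elder, K.R. and M. Grant}, [2004], {\em Modeling elastic and
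plastic deformations in nonequilibrium processing using phase field crystals},
Phys. Rev. E, {\bf 70}, 051605.
\bibitem{GM} {\sc Gotay, M.J. and J.E. Marsden}, [1992], {\em
Stress-energy-momentum tensors and the Belinfante--Rosenfeld formula}, Contemp.
Math., {\bf 132}, 367--392.
\bibitem{HL} {\sc Harvey, R. and H.B. Lawson}, [1982], {\em Calibrated
geometries}, Acta Math., {\bf 148}, 47--157.
\bibitem{HR} {\sc Heitmann, R.C. and C. Radin}, [1980], {\em The ground state
for sticky disks}, J. Stat. Phys., {\bf 22}, 281--287.
\bibitem{IZ} {\sc Ignat, R. and H. Zorgati}, [2020], {\em Dimension reduction
and optimality of the uniform state in a phase-field-crystal model involving a
higher-order functional}, J. Nonlinear Sci., {\bf 30}, 261--282.
\bibitem{LM} {\sc Leizarowitz, A. and V.J. Mizel}, [1989], {\em One dimensional
infinite-horizon variational problems arising in continuum mechanics}, Arch.
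Rational Mech. Anal., {\bf 106}, 161--194.
\bibitem{MS} {\sc Marsden, J.E. and S. Shkoller}, [1999], {\em Multisymplectic
geometry, covariant Hamiltonians, and water waves}, Math. Proc. Camb. Phil.
Soc., {\bf 125}, 553--575.
\bibitem{Mi} {\sc Mielke, A.}, [1997], {\em Instability and stability of rolls
in the Swift--Hohenberg equation}, Comm. Math. Phys., {\bf 189}, 829--853.
\bibitem{MiS} {\sc Mielke, A. and G. Schneider}, [1995], {\em Attractors for
modulation equations on unbounded domains: existence and comparison},
Nonlinearity, {\bf 8}, 743--768.
\bibitem{Mu} {\sc M\"uller, S.}, [1993], {\em Singular perturbations as a
selection criterion for periodic minimizing sequences}, Calc. Var., {\bf 1},
169--204.
\bibitem{OK} {\sc Ohta, T. and K. Kawasaki}, [1986], {\em Equilibrium morphology
of block copolymer melts}, Macromolecules, {\bf 19}, 2621--2632.
\bibitem{SCN} {\sc Shirokoff, D., R. Choksi, and J.-C. Nave}, [2015], {\em
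Sufficient conditions for global minimality of metastable states in a class of
non-convex functionals: a simple approach via quadratic lower bounds}, J.
Nonlinear Sci., {\bf 25}, 539--582.
\bibitem{SwH} {\sc Swift, J. and P.C. Hohenberg}, [1977], {\em Hydrodynamic
fluctuations at the convective instability}, Phys. Rev. A, {\bf 15}, 319--328.
\bibitem{Th} {\sc Theil, F.}, [2006], {\em A proof of crystallization in two
dimensions}, Comm. Math. Phys., {\bf 262}, 209--236.
\bibitem{Zy} {\sc Zygmund, A.}, [1974], {\em On Fourier coefficients and
transforms of functions of two variables}, Studia Math., {\bf 50}, 189--201.
\end{thebibliography}
\end{document}
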